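\documentclass[reqno]{amsart}
\usepackage{amssymb}
\usepackage{amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true, linkcolor=blue]{hyperref}

\newcommand{\mc}{\mathcal}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\les}{\lesssim}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\G}{\mathsf G}
\newcommand{\tn}[1]{|\!|\!| #1 |\!|\!|}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\lb}{\label}
\DeclareMathOperator{\dist}{dist}

\newtheorem{proposition}{Proposition}
\newtheorem{theorem}[proposition]{Theorem}

\title[Dispersive estimates on Lorentzian manifolds]{Dispersive estimates for the wave equation on Kerr black holes and other Lorentzian manifolds with conjugate points}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
We obtain unweighted $L^1 \to L^\infty$ estimates, with the sharp decay rate $t^{-1}$, for the wave equation on asymptotically flat four-dimensional Lorentzian manifolds. No condition is placed on conjugate points.

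The main result states that such an estimate follows from local energy decay. Near infinity the metric is stationary and may carry mass. In the interior it may be large, time-dependent, and trapping.

The result applies to every subextremal Kerr black hole and to nontrapping stationary metrics with such an end. In both cases the data need $1+\epsilon$ more derivatives than in Minkowski space. An example shows that in general the loss of one derivative cannot be reduced.

The proof uses a Sobolev inequality for integral kernels in place of a parametrix.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
\subsection{Setup}
Let $\Sigma$ be a smooth three-dimensional manifold, possibly with boundary, which is the union of a compact set and an end $\{x \in \R^3 \mid |x| \geq R_0\}$. Extend $r=|x|$ by values less than $R_0$ off the end and let $\Sigma_R=\{r \leq R\}$. Function spaces on $\Sigma$ are defined using a fixed Riemannian metric that is Euclidean on the end.

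Let $g$ be a smooth Lorentzian metric on $\mc M=\R \times \Sigma$. We study the Cauchy problem
\be\lb{wave}
\Box_g u=0,\quad u(0)=u_0,\quad \partial_t u(0)=u_1
\ee
under three assumptions.

\smallskip
\noindent\textbf{(A) Uniformity.} Both $g$ and $g^{-1}$ are bounded with all their derivatives, and the slices $\{t\} \times \Sigma$ are uniformly spacelike. The boundary $\R \times \partial\Sigma$, if present, is spacelike and future-directed causal curves cross it outward. Thus no boundary condition is needed.

\smallskip
\noindent\textbf{(B) Asymptotic flatness.} On the end, $g$ does not depend on $t$. If $m$ is the Minkowski metric and $\Omega$ is any of the rotations $x_i\partial_j-x_j\partial_i$, then for some $\delta>0$ and every multi-index $\gamma$
\be\lb{af}
|\partial^\gamma (g-m)| \les r^{-1-|\gamma|},\qquad |\partial^\gamma \mc L_\Omega g| \les r^{-1-\delta-|\gamma|}.
\ee
This allows a spherically symmetric term of size $1/r$, such as the one produced by mass, plus an arbitrary short-range term.

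\smallskip
\noindent\textbf{(C) Local energy decay with loss $\kappa \geq 0$.} For each $R$ and each integer $k \geq 0$, the forward solution of $\Box_g w=F$, $F \in C^\infty_c(\R \times \Sigma_R)$, satisfies
\be\lb{led}
\|w\|_{H^{k+1}(\R \times \Sigma_R)} \leq C_{k, R} \|F\|_{H^{k+\kappa}(\R \times \Sigma)}.
\ee
Here $F$ need not vanish at $\R \times \partial \Sigma$. The parameter $\kappa$ accounts for trapped light rays.

\subsection{Results}
In Minkowski space, solutions decay uniformly like $t^{-1}$ when $(u_0, u_1) \in W^{2, 1} \times W^{1, 1}$. Our main theorem shows that this rate survives large perturbations, whatever caustics they create.

\begin{theorem}\lb{thm1}
Assume (A), (B), and (C), and let $\sigma>3+3\kappa$. Then for $t \geq 0$ the solution of (\ref{wave}) satisfies
\be\lb{main}
\|u(t)\|_{L^\infty(\Sigma)} \les \la t \ra^{-1} \big(\|u_0\|_{W^{\sigma, 1}}+\|u_1\|_{W^{\sigma-1, 1}}\big).
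\ee
\end{theorem}

Neither side of (\ref{main}) has a spatial weight, so the estimate is uniform in the positions of both source and observer. The rate cannot be improved for any metric satisfying (B), since moving the data to infinity recovers the Minkowski equation.

The principal application is to the Kerr metric with mass $M$ and specific angular momentum $\mathfrak a$. Take $\Sigma=\{r \geq M\}$, which contains the event horizon. Take a stationary spacelike foliation that crosses the future horizon and agrees with the Boyer--Lindquist one for large $r$.

\begin{theorem}\lb{thm2}
On every Kerr spacetime with $|\mathfrak a|<M$, estimate (\ref{main}) holds for all $\sigma>3$.
\end{theorem}

Without trapping, assumption (C) is automatic and the exponent $3$ is optimal.

\begin{theorem}\lb{thm3}
Let $\Sigma=\R^3$ and let $g$ be a stationary metric satisfying (A) and (B), for which $\partial_t$ is timelike and no null geodesic is trapped. Then (\ref{main}) holds for all $\sigma>3$.

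There are such metrics, static, equal to $m$ outside a cylinder $\R \times \{r \leq 3\}$, and arbitrarily close to $m$ in $C^\infty$, for which (\ref{main}) fails for every $\sigma<3$.
\end{theorem}

We do not treat the endpoint $\sigma=3$, and we do not determine the best exponent for the Kerr metric itself. Assumption (B) excludes spacetimes that radiate to infinity.

\subsection{History of the problem}
Beceanu \cite{Bec} proved $L^1 \to L^\infty$ estimates for small perturbations of three-dimensional hyperbolic space, by constructing the propagator from Jacobi fields. He proposed four-dimensional pseudo-Riemannian manifolds, especially Einstein manifolds, as a further case, and identified conjugate points as the difficulty. That question is the starting point of this paper.

Conjugate points cannot reasonably be assumed away in the asymptotically flat setting. A compactly supported perturbation of the Euclidean metric that has none is flat \cite{Cro}. On Kerr spacetime, light emitted from the axis is refocused on the axis, arbitrarily far from the black hole.

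Jia and Zhang \cite{JiaZha} recently allowed conjugate points on nontrapping asymptotically conic Riemannian manifolds. Their unweighted wave estimate at frequency $\lambda$ loses a factor $(1+\lambda t)^{1/2}$ for each unit of multiplicity of the conjugate points. In three dimensions this leaves $t^{-1/2}$ decay or none. Theorem \ref{thm3} shows that under (B) the loss is only in frequency.

Much is known about decay for localized or weighted data on black holes. See \cite{DoScSo} for weighted $L^1 \to L^\infty$ bounds on Schwarzschild, \cite{Tat}, \cite{MeTaTo}, and \cite{Hin} for Price's law, and the survey \cite{Sch}. These bounds deteriorate as the data move away from the black hole. Without weights, Strichartz estimates were proved in \cite{MetTat}, \cite{MMTT}, and \cite{Toh}. Integrated local energy decay in the full range $|\mathfrak a|<M$ is due to Dafermos, Rodnianski, and Shlapentokh-Rothman \cite{DaRoSh}. We know of no earlier unweighted $t^{-1}$ estimate on a rotating black hole.

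Several ideas used below come from earlier work. Deducing stronger estimates from local energy decay is the approach of \cite{MetTat}, \cite{Tat}, and \cite{MeTaTo}, and (\ref{af}) is modeled on the hypotheses of \cite{Tat}. Klainerman \cite{Kla} derived dispersive estimates from vector fields centered at the source. Controlling an operator through iterated commutators goes back to Beals \cite{Bea}. Our cutoff identities are of the kind used in \cite{SmiSog} and \cite{Bur}.

The new step is to let vector fields act on the source and the observer together. For a source at distance $d$ from the origin, we remove the perturbation inside radius $\sqrt d$, the Einstein radius of gravitational lensing \cite{Per}. The remaining propagator almost commutes with translations and with rotations about the source. Proposition \ref{sob} turns this into a pointwise bound. The removed part is controlled by the fraction of the energy that can pass through a ball of radius $\sqrt d$. The two bounds match when the metric decays like $1/r$. In particular, the caustics never have to be described.

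\section{Preliminaries}
\subsection{Notations}
\begin{itemize}
\item $\partial=(\partial_t, \nabla)$, $D_t=-i\partial_t$, and $\la t \ra=(1+t^2)^{1/2}$
\item $B(z, R)$ is a Euclidean ball, $B_R=B(0, R)$, and $A_j=\{2^j \leq |x|<2^{j+1}\}$ for $j \in \Z$
\item $\chi$ is a fixed smooth function with $\chi=1$ on $(-\infty, 1]$ and $\chi=0$ on $[2, \infty)$
\item for an operator or a kernel $T$, $\|T\|$ is its operator norm on $L^2(\R^3)$
\item $\|u\|_{LE}=\sup_j 2^{-j/2}\|u\|_{L^2(\R \times A_j)}$, $\|F\|_{LE^*}=\sum_j 2^{j/2}\|F\|_{L^2(\R \times A_j)}$, and $Y=L^1_tL^2_x+LE^*$.
\end{itemize}

\subsection{A Sobolev inequality for kernels}
A vector field $Z$ on $\R^3$ acts on a kernel by $ZT=(Z_x+Z_y)T(x, y)$. If $Z$ is divergence-free, then $ZT$ is the kernel of $[Z, T]$.

\begin{proposition}\lb{sob}
Let $D=|x_0-y_0| \geq 1$ and let $1 \leq a \leq b$, $ab \leq C_0D$. Let $Z^I$ denote products of the vector fields
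\be\lb{fields}
a\partial_i,\qquad b^{-1}\big((x-y_0)_i\partial_j-(x-y_0)_j\partial_i\big).
\ee
Then every smooth kernel $T$ satisfies
$$
|T(x_0, y_0)| \leq C(C_0) \frac b {aD} \sum_{|\alpha|+|\gamma|+|I| \leq 4} \|\partial_x^\alpha \partial_y^\gamma Z^I T\|.
$$
\end{proposition}
\begin{proof}
Take $y_0=0$ and $x_0=De_3$. For $\xi, \eta \in Q=[-\frac12, \frac12]^3$ set
$$
x=(D+\xi_3)\theta,\quad \theta=\Big(\frac{\xi_1}b, \frac{\xi_2}b, \sqrt{1-\frac{\xi_1^2+\xi_2^2}{b^2}}\Big),\qquad y=(a\eta_1, a\eta_2, \eta_3).
$$
The two Jacobians are comparable to $(D/b)^2$ and $a^2$. Hence a kernel of norm $1$ on $L^2(\R^3)$, written in the variables $(\xi, \eta)$, has norm $O(b/(aD))$ on $L^2(Q)$.

Call a vector field on $Q \times Q$ admissible if it is a combination of $\partial_x$, $\partial_y$, and the fields $Z_x+Z_y$, with coefficients uniformly bounded in $C^\infty(Q \times Q)$. We claim that all coordinate fields are admissible. This is clear for $\partial_{\xi_3}=\theta \cdot \nabla_x$ and $\partial_{\eta_3}=\partial_{y_3}$. For $i=1, 2$ and $Z=b^{-1}(x_3\partial_i-x_i\partial_3)$,
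$$
\theta_3\, \partial_{\xi_i}=Z_x=(Z_x+Z_y)-\frac {\eta_3} b \partial_{y_i}+\frac a b \eta_i \partial_{y_3},
$$
so $\partial_{\xi_i}$ is admissible. Finally $\partial_{\eta_i}=a(\partial_{x_i}+\partial_{y_i})-a\partial_{x_i}$, where
$$
a\partial_{x_i}=\frac a b \xi_i \partial_{\xi_3}+\frac {ab}{D+\xi_3} \sum_{j=1}^2 (\delta_{ij}-\theta_i\theta_j)\partial_{\xi_j}.
$$
This proves the claim.

The commutator of $\partial_i$ with a field (\ref{fields}) is a constant vector field of length at most $1$. Therefore each derivative of $T$ of order at most four in $(\xi, \eta)$ is a combination of the kernels in the statement, with coefficients bounded in $C^\infty(Q \times Q)$. Multiplying a kernel by such a coefficient increases its norm by a bounded factor, as one sees by expanding the coefficient in a Fourier series.

Since $H^2(Q) \subset C(Q)$, there are $f_\alpha \in L^2(Q)$ such that $v(0)=\sum_{|\alpha| \leq 2} \int_Q f_\alpha \partial^\alpha v$. Applying this formula in both $\xi$ and $\eta$ finishes the proof.
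\end{proof}

\subsection{The model operators}
For a real symmetric tensor $k=(k^{\alpha\beta}(x))_{0 \leq \alpha, \beta \leq 3}$ write $V_k=\partial_\alpha k^{\alpha\beta} \partial_\beta$, and let
$$
P_h=\partial_t^2-\Delta+V_h \quad\text{on } \R^{1+3}.
$$
For $\nu \geq 1$, let $\mc H_\nu$ be the class of smooth tensors $h$, vanishing near $x=0$, such that for every $\gamma$
\begin{gather}
\lb{h1} \sum_j \sup_{A_j} |x|^{|\gamma|} |\partial^\gamma h| \leq C_\gamma \epsilon_0,\\
\lb{h2} \sup_x |x|^{1+|\gamma|}|\partial^\gamma h|+\sum_j \sup_{A_j} |x|^{1+|\gamma|}|\partial^\gamma \mc L_\Omega h| \leq C_\gamma \nu.
\end{gather}
The parameter $\nu$ will arise from rescaling a high frequency to $1$. We shall multiply $h$ by cutoffs such as $\chi(|x|/R)$ a bounded number of times. This changes each $C_\gamma$ by a factor independent of $R$, and we keep the name $\mc H_\nu$. The number $\epsilon_0$ is small in terms of finitely many $C_\gamma$. \emph{All implicit constants are uniform in $\nu$ and in $h \in \mc H_\nu$.}

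Let $G^\pm$ be the forward and backward inverses of $P=P_h$ and let $E=G^+-G^-$. Their kernels are written $G^\pm(t, x, y)$ and $E(t, x, y)$, with $t$ the time difference. Since $G^+(t, x, y)=G^-(-t, y, x)$, the estimates below also hold with $x$ and $y$ exchanged. The kernel $E$ solves the homogeneous equation in $(t, x)$ and in $(-t, y)$.

We use the local energy estimate for small perturbations of Metcalfe and Tataru \cite{MetTat}; see \cite[Theorem 1.7]{MeStTa}. If (\ref{h1}) holds for $|\gamma| \leq 2$ with $\epsilon_0$ small, then $u=G^\pm F$ satisfies
\be\lb{mt}
\|\partial u\|_{L^\infty L^2}+\|(\partial u, |x|^{-1}u)\|_{LE} \les \|F\|_Y.
\ee
In \cite{MeStTa} the weights involve $\la x \ra$. The form (\ref{mt}) follows by applying that statement to $h(\eta x)$, rescaling, and letting $\eta \to 0$. In particular $\|\partial_t E(t)\| \les 1$ and $\|E(t)\| \les |t|$.

Next, at each fixed time and for every $z$,
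\be\lb{ell}
\|v\|_{H^2(B(z, 1))} \les \sum_{j \leq 3} \|\partial_t^j v\|_{L^2(B(z, 2))}+\sum_{j \leq 1} \|\partial_t^j Pv\|_{L^2(B(z, 2))}.
\ee
Indeed, multiplying the equation by $\eta^2 \bar v$, for a cutoff $\eta$, and integrating by parts in $x$ bounds $\nabla v$. The same argument bounds $\nabla \partial_t v$. Then use $\|\nabla^2(\eta v)\|_2=\|\Delta(\eta v)\|_2$. The terms with $\nabla h=O(\epsilon_0/|x|)$ are handled by Hardy's inequality. Where $|x| \gtrsim 1$ all derivatives of $h$ are bounded, so (\ref{ell}) has the usual higher-order versions there.

Fix $\varphi \in C^\infty_c(\{\frac14<|\omega|<4\})$ and let
$$
\G^\pm=\varphi(D_t)G^\pm,\qquad K=K_h=\varphi(D_t)E.
$$
A time derivative only changes $\varphi$, so every estimate for these kernels also holds for their time derivatives. Applying (\ref{ell}) in each variable gives
\be\lb{point}
|K(t, x, y)| \les \sum_{j \leq 6} \|1_{B(x, 2)}\, \partial_t^j K(t)\, 1_{B(y, 2)}\| \les 1.
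\ee

We record two consequences of finite propagation speed. Let $\tau=|t| \geq 1$.
\begin{itemize}
\item[(F1)] If $|x-y| \geq 8\tau$, then $|K(t, x, y)| \les \tau^{-3}$.
\item[(F2)] If $h=h'$ on $B(z, 20\tau)$, then $K_h(t)-K_{h'}(t)$ is $O(\tau^{-3})$ in norm on $L^2(B(z, 10\tau))$, and pointwise on $B(z, 8\tau) \times B(z, 8\tau)$.
\end{itemize}
Indeed, the speed is at most $2$. So the relevant part of $E(s)$, or of $E_h(s)-E_{h'}(s)$, vanishes for $|s| \leq 2\tau$ and has norm $O(|s|)$ otherwise. Convolve with the Schwartz kernel of $\varphi(D_t)$ and use (\ref{ell}) in each variable.

Commutators will be estimated using the norms
$$
\|u\|_X=\|(u, \partial u)\|_{L^\infty L^2}+\|(u, \partial u, \min(1, |x|)\partial^2 u)\|_{LE},\qquad [k]=\sum_j \sup_{A_j}\big(\la x \ra |k|+|x||\nabla k|\big).
$$

\begin{proposition}\lb{chain}
Let $G$ be $G^+$ or $G^-$, let $n \geq 0$, and let $T=\varphi(D_t)GV_{k_1}G \cdots V_{k_n}G$. Then
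$$
\|T\|_{Y \to X}+\sup_t \big(\|T(t)\|+\|\nabla_x T(t)\|+\|\nabla_y T(t)\|\big) \les [k_1] \cdots [k_n].
$$
\end{proposition}
\begin{proof}
Let $u=\varphi(D_t)GF$. By (\ref{mt}) and the frequency localization, only $\nabla^2 u$ remains to be estimated in $\|u\|_X$. Put $\ell=\min(1, 2^j)$. Interior elliptic regularity on balls of radius $\ell/4$ gives, with $\tilde A_j$ a slightly larger annulus,
$$
\ell \|\nabla^2 u\|_{L^2(\R \times A_j)} \les \|(\partial u, \partial\partial_t u)\|_{L^2(\R \times \tilde A_j)}+\ell\|\varphi(D_t)F\|_{L^2(\R \times \tilde A_j)} \les 2^{j/2}\|F\|_Y.
$$
Thus $\varphi(D_t)G:Y \to X$. The definitions give $\|V_k u\|_{LE^*} \les [k]\|u\|_X$. All factors of $T$ commute with $D_t$, so a frequency cutoff can be attached to each $G$, and the first bound follows.

For the others, apply $T$ to $\psi(t)f(x)$, where $\psi$ is a Schwartz function with $\hat\psi=1$ on the support of $\varphi$. The bound on $\nabla_y T$ follows by transposition.
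\end{proof}

If $Z$ is a spatial translation or rotation, then
\be\lb{comm}
[Z, G]=-GV_{\mc L_Z h}G,\qquad [Z, V_k]=V_{\mc L_Z k}.
\ee
So Proposition \ref{chain} controls iterated commutators of $\G^\pm$ with such fields.

\section{Small long-range perturbations}
In the first three subsections $h \in \mc H_\nu$ and the frequency is of size $1$.

\subsection{Waves that pass near the origin}
\begin{proposition}\lb{out}
For $\beta \geq \nu$ and all $t$ and $x$,
$$
\|\G^\pm(t, x, \cdot)\|_{L^2(B_\beta)}+\beta^{-1/2}\|\G^\pm(\cdot, x, \cdot)\|_{L^2(\R \times B_\beta)} \les \frac \beta {\beta+|x|}.
$$
\end{proposition}
\begin{proof}
Let $F$ be supported in $\R \times B_\beta$, with either $\|F\|_{L^1L^2} \leq 1$ or $\beta^{1/2}\|F\|_{L^2} \leq 1$, and let $u=\G^\pm F$. By duality we must show that $|u| \les \beta/(\beta+|x|)$.

We have $\|F\|_Y \les 1$ and $\|\partial_t^j Pu\|_{L^\infty L^2} \les 1$. Proposition \ref{chain} and (\ref{ell}) give $|u| \les 1$, which suffices for $|x| \leq 4\beta$.

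Let $\chi_*=\chi(|x|/2\beta)$ and $v=(1-\chi_*)u$. Then $v=G^\pm F'$, where $F'=-[P, \chi_*]u$ is supported in $2\beta \leq |x| \leq 4\beta$. Near this annulus $Pu=0$, and $u$ and its time derivatives have $L^2$ norm $O(\beta^{1/2})$. The coefficients of $[P, \chi_*]$ are $O(\beta^{-1})$. By elliptic regularity $\|\partial^\gamma F'\|_{L^2} \les \beta^{-1/2}$, hence
$$
\|(\Omega/\beta)^j F'\|_{LE^*} \les 1,\quad j \leq 2.
$$
By (\ref{h1}) and (\ref{h2}), $[\mc L_\Omega^j h] \les \nu \leq \beta$ for $j \geq 1$. Thus (\ref{comm}) and Proposition \ref{chain} give $\|\Omega^j v\|_{L^\infty H^1} \les \beta^j$ for $j \leq 2$.

For any $f$ one has $r\|f(r\,\cdot)\|_{L^2(\mathbb S^2)} \les \|f\|_{H^1(\R^3)}$. Agmon's inequality on the sphere now yields, with $r=|x|$,
$$
|v(t, x)| \les \|v(t, r\,\cdot)\|_{L^2(\mathbb S^2)}^{1/2}\|v(t, r\,\cdot)\|_{H^2(\mathbb S^2)}^{1/2} \les \beta/r. \qedhere
$$
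\end{proof}

\subsection{Inside the light cone}
\begin{proposition}\lb{inside}
There is $c \in (0, 1)$, independent of $\varphi$, with the following property. Let $\tau=|t| \geq \nu$ and $|z| \leq 100\tau$, and suppose that $h(x)=0$ for $|x|^2<\nu|z|$. Then for $B=B(z, c\tau)$
$$
\|1_B K(t) 1_B\| \les (\nu/\tau)^3.
$$
\end{proposition}
For $z=0$ the support condition is empty.
\begin{proof}
By (F2) we may multiply $h$ by $\chi(|x|/200\tau)$. Let $\Lambda=\sqrt{\nu\tau}$ and $k_j=((x-z) \cdot \nabla)^j h$. Then
$$
|k_j|+|x||\nabla k_j| \les \Big(1+\frac{|z|}{|x|}\Big)^j \sum_{|\gamma| \leq j+1} |x|^{|\gamma|}|\partial^\gamma h|.
$$
Sum over the annuli meeting $\{\sqrt{\nu|z|} \leq |x| \leq 400\tau\}$, using (\ref{h1}) and $|x|^{1+|\gamma|}|\partial^\gamma h| \les \min(|x|, \nu)$. For $j \geq 1$ this gives
$$
[k_j] \les \nu\log(2\tau/\nu)+\nu(\tau/\nu)^{j/2} \les \Lambda^j.
$$

Write $s$ for the time variable. The scaling field $S=s\partial_s+(x-z) \cdot \nabla$ satisfies
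$$
[S, G^\pm]=2G^\pm-G^\pm V_{k_1}G^\pm,\quad [S, V_{k_j}]=-2V_{k_j}+V_{k_{j+1}},\quad [S, \varphi(D_s)]=-D_s\varphi'(D_s).
$$
The kernel of $[S, T]$ is $(\mc S+4)T$, where
$$
\mc S=s\partial_s+(x-z) \cdot \nabla_x+(y-z) \cdot \nabla_y.
$$
Let $K_j=\mc S^j K$. Its time frequencies lie in $\{\frac14<|\omega|<4\}$, and by Proposition \ref{chain}
\be\lb{crude}
\|K_j(s)\|+\|\partial_{s, x, y} K_j(s)\| \les \Lambda^j \quad\text{for all } s.
\ee

We show that $\mc S$ is elliptic, of size $\tau$, near $\{t\} \times B \times B$. Let $\rho(x)=\la \dist(x, B) \ra^{-4}$, so that $|\nabla\rho| \leq 4\rho$. Define a norm of Peetre maximal type by
$$
\tn{T}=\sup_s\, \la s-t \ra^{-4}\|\rho\, T(s) \rho\|.
$$
For kernels with the above time frequencies, $\partial_s$ and its inverse are convolutions with fixed Schwartz functions, so $\tn{\partial_s T} \sim \tn{T}$. Put
$$
m_j=\Lambda^{-j}\tn{K_j},\qquad n_j=\Lambda^{-j}\tn{\nabla_x K_j},\qquad N_j=m_0+\dots+m_j.
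$$

Applying $(\mc S+2)^j$ to $PK=0$ gives, in the variables $(s, x)$,
$$
PK_j=-\sum_{i<j} \binom j i V_{k_{j-i}}K_i.
$$
Apply both sides to $\rho f$, pair with $\rho^2 K_j(s)\rho f$, and integrate the outer spatial derivatives by parts. Since $\|k_i\|_\infty \les \Lambda^i$, we obtain
$$
n_j^2 \les (m_j+n_j)\Big(m_j+\sum_{i<j}(m_i+n_i)\Big).
$$
By induction $n_j \les N_j$, with constants independent of $c$ and $\varphi$. The same holds for $\nabla_y$.

Now use the identity
$$
t\,\partial_s K_j=K_{j+1}-(s-t)\partial_s K_j-(x-z) \cdot \nabla_x K_j-(y-z) \cdot \nabla_y K_j.
$$
Where one of the factors $|s-t|$, $|x-z|$, $|y-z|$ exceeds $2c\tau$, its product with the corresponding weight is $O((c\tau)^{-3})$, and we use (\ref{crude}). It follows that for $j \leq 5$
$$
N_j \leq C\frac \Lambda \tau N_{j+1}+CcN_j+C'\tau^{-4},
$$
where only $C'$ depends on $c$ and $\varphi$. Choose $c$ with $Cc \leq \frac12$. Since $N_6 \les 1$, iteration gives $N_0 \les (\Lambda/\tau)^6=(\nu/\tau)^3$.
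\end{proof}

\subsection{The pointwise bound}
\begin{proposition}\lb{disp}
For all $t$, $x_0$, and $y_0$,
$$
|K(t, x_0, y_0)| \les \frac \nu {\nu+|t|}.
$$
\end{proposition}
\begin{proof}
Let $\tau=|t|$ and $D=|x_0-y_0|$. By (\ref{point}) and (F1) we may assume that $c\tau \geq 4\nu$ and $D<8\tau$.

\emph{Reductions.} Suppose that $|y_0|>100\tau$. By (F2) we may multiply $h$ by $\chi(|x-y_0|/20\tau)$. The derivatives of order $j$ of the new tensor are $O(\min(\epsilon_0, \nu/\tau)\tau^{-j})$. After moving the origin to a point at distance $100\tau$ from $y_0$, it again belongs to $\mc H_\nu$. Exchanging the two points if needed, we may therefore assume that
$$
|y_0| \leq 100\tau,\qquad |y_0| \leq |x_0|.
$$
If $|x_0| \leq c\tau/2$, use Proposition \ref{inside} with $z=0$ and (\ref{point}). So assume $|x_0|>c\tau/2$. If $|y_0| \leq 100\nu$, then Proposition \ref{out} with $\beta=102\nu$ and (\ref{ell}) in $y$ give $|K| \les \nu/|x_0|$, as required.

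\emph{Removing the center.} In the remaining case let
$$
\beta=\sqrt{\nu|y_0|},\qquad h'=(1-\chi(|x|/\beta))h,\qquad \chi_*=\chi(|x|/2\beta).
$$
Then $\nu \leq \beta \leq |y_0|/10$. Since $h=h'$ on the support of $1-\chi_*$,
$$
G^\pm_h(1-\chi_*)=(1-\chi_*)G^\pm_{h'}+G^\pm_h[P, \chi_*]G^\pm_{h'}.
$$
Apply $\varphi(D_t)$ and attach a frequency cutoff to both propagators in the last term. Estimate its kernel by the Cauchy--Schwarz inequality and Proposition \ref{out}, with $6\beta$ in place of $\beta$. The derivative in $[P, \chi_*]$ is controlled by (\ref{ell}), because $\G^\pm_{h'}(\cdot, \cdot, y_0)$ solves the homogeneous equation in $B_{6\beta}$. The result is
$$
|(K_h-K_{h'})(t, x_0, y_0)| \les \frac {\beta^{3/2}}{|x_0|} \cdot \frac 1 \beta \cdot \frac {\beta^{3/2}}{|y_0|}=\frac \nu {|x_0|} \les \frac \nu \tau.
$$

\emph{The remaining propagator.} If $D \leq c\tau/2$, Proposition \ref{inside} applies to $h'$ with $z=y_0$ and we conclude by (\ref{point}). Otherwise we use Proposition \ref{sob} with
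$$
a=\beta/\nu=|y_0|/\beta,\qquad b=\beta,\qquad ab=|y_0| \les D.
$$
Each field (\ref{fields}) is a combination of $a\partial_i$ and $\Omega/\beta$ with bounded constant coefficients. Let $k$ be an iterated Lie derivative of $h'$ along these latter fields. If at least one translation occurs, then
$$
|x|^{|\gamma|}|\partial^\gamma k| \les a\nu|x|^{-2}.
$$
Since $k$ is supported in $|x| \geq \beta$, it follows that $[k] \les a\nu/\beta=1$. If only rotations occur, then $[k] \les \nu/\beta \leq 1$. In both cases all derivatives of $k$ are bounded.

By (\ref{comm}) and Proposition \ref{chain}, the kernels $Z^IK_{h'}(t)$ and their time derivatives have norm $O(1)$. Moreover $P_{h'}Z^IK_{h'}$ is a sum of terms $-V_kZ^JK_{h'}$ with $|J|<|I|$, and likewise in $y$. Elliptic regularity and induction on $|I|$, first in $x$ and then in $y$, give
$$
\|\partial_x^\alpha\partial_y^\gamma Z^IK_{h'}(t)\| \les 1.
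$$
Hence $|K_{h'}(t, x_0, y_0)| \les b/(aD)=\nu/D \les \nu/\tau$.
\end{proof}

\subsection{All frequencies}
For $\mu \in 2^\Z$ let $E_\mu=\varphi(D_t/\mu)E$, with $\varphi$ generating a dyadic partition of unity. Superscripts denote the inhomogeneous decomposition: $E^\mu=E_\mu$ for $\mu \geq 2$ and $E^1=\sum_{\mu \leq 1}E_\mu$. Nothing is left at frequency zero, because $Ef \in L^2(\R \times B_R)$ for $f \in L^2$ by (\ref{mt}). Decompose $G^+=\sum_{\mu \geq 1} G^\mu$ in the same way.

\begin{proposition}\lb{model}
Let $h \in \mc H_1$ and fix $R$. For $\mu \geq 1$ and all $t$, $x$, $y$,
\begin{gather}
\lb{ma} |E^\mu(t, x, y)| \les \mu^2 \la t \ra^{-1},\\
\lb{mb} \|\la t \ra E^\mu(t, x, \cdot)\|_{L^2(\R \times B_R)}+\|\la t \ra E^\mu(t, \cdot, y)\|_{L^2(\R \times B_R)} \les \mu^{1/2},\\
\lb{mcc} \|1_{B_R}G^\mu(t)1_{B_R}\| \les \mu^{-1}\la t \ra^{-2}.
\end{gather}
Each time derivative costs a factor $\mu$. For $\mu \geq 2$ the bounds hold for any choice of $\varphi$.
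\end{proposition}
\begin{proof}
We have $E_\mu(t, x, y)=\mu^2K(\mu t, \mu x, \mu y)$, where $K$ corresponds to $h(\cdot/\mu) \in \mc H_\nu$ and $\nu=\max(1, \mu)$. Proposition \ref{disp} gives $|E_\mu| \les \mu\nu\la t \ra^{-1}$, hence (\ref{ma}).

Next, for any fixed $R$,
$$
\|(\nu+|t|)K(t, x, \cdot)\|_{L^2(\R \times B_{R\nu})} \les \nu^{3/2}.
$$
For $|t| \leq C(\nu+|x|)$ this follows from Proposition \ref{out}. For larger $|t|$ it follows from Proposition \ref{inside} with $z=0$ and (\ref{ell}) in $x$. When $\mu \geq 2$, rescaling gives (\ref{mb}). When $\mu \leq 1$, apply (\ref{ell}) in $y$ before rescaling. This gives $\|\la t \ra E_\mu(t, x, y)\|_{L^2_t} \les \mu^{1/2}$ for $|y| \leq R$, which is summable.

Finally, by Proposition \ref{inside} and (\ref{point}), $\|1_{B_R}E_\mu(t)1_{B_R}\|$ is $O(\mu^{-1}\la t \ra^{-3})$ for $\mu \geq 1$ and $O(\mu^2\la \mu t \ra^{-3})$ for $\mu \leq 1$. This proves (\ref{mcc}) with $E^\mu$ in place of $G^\mu$. Since $G^+=1_{t>0}E$ and $\|E(t)\| \les |t|$,
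$$
\|G^\mu(t)-1_{t>0}E^\mu(t)\| \les (\mu|t|)^{-2} \quad\text{for } |t| \geq 1.
$$
For $|t| \leq 1$, (\ref{mcc}) follows from $\|\partial_tG^+(t)\| \les 1$ and $\|G^+(t)\| \les |t|$.
\end{proof}

\section{From kernel bounds to decay estimates}
\subsection{Large perturbations}
\begin{proof}[Proof of Theorem \ref{thm1}]
Let $P=-\sqrt{|g|}\,\Box_g$, where $\sqrt{|g|}$ is the volume density relative to the reference metric. On the end, $P=P_h$ with $h=m^{-1}-\sqrt{|g|}\,g^{-1}$, and $h$ obeys the same bounds (\ref{af}) as $g-m$.

Take $R_*$ large and let $\chi_j=\chi(r/4^jR_*)$. Then $h_0=(1-\chi_0)h$ belongs to $\mc H_1$, with $\epsilon_0=1/R_*$. Let $P_0=P_{h_0}$, so that $P_0=P$ for $r \geq 2R_*$. From now on $G=G^+$ and $E$ refer to $P_0$.

By a Littlewood--Paley decomposition of the data, it suffices to consider $\lambda \geq 1$ and smooth data with
\be\lb{data}
\lambda\|u_0\|_{W^{k, 1}}+\|u_1\|_{W^{k, 1}} \leq C_k\lambda^k \quad\text{for all } k \geq 0,
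\ee
and to prove for small $\epsilon>0$ that
\be\lb{goal}
\|u(t)\|_{L^\infty} \les \lambda^{2+3\kappa+3\epsilon}\la t \ra^{-1}.
\ee
Indeed, data of norm one in $W^{\sigma, 1} \times W^{\sigma-1, 1}$ are dyadic sums of such pieces, with coefficients $O(\lambda^{1-\sigma})$.

\smallskip
\emph{Step 1: reduction to a localized source.}
Let $U$ solve $P_0U=0$ with data $(1-\chi_2)(u_0, u_1)$. Then $U=\partial_tEf_0+Ef_1$, where $\lambda\|f_0\|_1+\|f_1\|_1 \les 1$. By the equation, the data of $\lambda^{-N}\partial_t^NU$ also satisfy (\ref{data}). Thus the part of $U$ with time frequency $\mu$ obeys the bounds (\ref{ma}) and (\ref{mb}), with an extra factor $\min(1, \lambda/\mu)^N$ for any $N$. Summing in $\mu$,
\be\lb{U}
\|U(t)\|_\infty \les \lambda^2\la t \ra^{-1},\qquad \|\la t \ra\partial_t^jU\|_{L^2(\R \times B_R)} \les \lambda^{j+1/2}.
\ee
Spatial derivatives are recovered from the ellipticity of the spatial part of $P_0$:
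\be\lb{ell2}
\|v\|_{H^{k+1}(I \times B_R)} \les \sum_{j \leq k+1}\|\partial_t^jv\|_{L^2(I' \times B_{R+1})}+\|P_0v\|_{H^k(I' \times B_{R+1})},
\ee
where $I$ is any interval and $I'$ is its unit neighborhood.

Let $U'$ solve $PU'=0$ with data $\chi_2(u_0, u_1)$. Since $W^{3, 1} \subset L^\infty$, these data have size $\lambda^{k+3/2}$ in $H^{k+1} \times H^k$. The energy estimate and Agmon's inequality
\be\lb{agmon}
\|v\|_{L^\infty} \les \|v\|_{H^1}^{1/2}\|v\|_{H^2}^{1/2}
\ee
give $|U'| \les \lambda^2$ for $0 \leq t \leq 1$.

Let $\zeta(t)=1-\chi(2t)$. For $t \geq 0$,
$$
u=(1-\chi_1)U+(1-\zeta)U'+w,
$$
where $w$ is the forward solution of
$$
Pw=F=1_{t>0}[P, \chi_1]U+[P, \zeta]U'.
$$
By finite propagation speed, $F$ is smooth and $\chi_3F=F$. By (\ref{U}) and (\ref{ell2}),
\be\lb{F}
\|F\|_{H^k(\{t \geq T\})} \les \lambda^{k+3/2}\la T \ra^{-1},\quad T \geq 0.
\ee
It remains to prove (\ref{goal}) for $w$.

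\smallskip
\emph{Step 2: local decay.}
Say that $e(T)$ is a bound for $w$ if, for all $k$, $R$, and $T \geq 0$,
$$
\|w\|_{H^{k+1}([T, \infty) \times \Sigma_R)} \leq C_{k, R}\,\lambda^ke(T).
$$
By (\ref{led}) and (\ref{F}), the constant $e_0=\lambda^{3/2+\kappa}$ is a bound. We claim that if $e(T)$ is a bound, then for $T \geq 4$ it may be replaced by
\be\lb{improve}
\lambda^{\kappa+\epsilon}\mc E,\quad\text{where } \mc E=T^{-1}e_0+T^{-1/2}e(T/4).
\ee

We have $(1-\chi_3)w=GF'$, with $F'=-[P, \chi_3]w$. Let $\phi(t)=\zeta(t/T)$ and
$$
q=[\phi, G]F'=\phi(1-\chi_3)w-G(\phi F').
$$
Then
\be\lb{q}
P_0q=[P, \phi](1-\chi_3)w,\qquad P\big(\phi w-(1-\chi_1)q\big)=\phi F+[P, \phi]\chi_3w+[P, \chi_1]q.
\ee

Write $q=\sum_{\mu \geq 1}q_\mu$, where $q_\mu=[\phi, G^\mu]F'$. Time derivatives can be distributed by either of the identities
$$
\partial_t[\phi, G^\mu]=[\phi', G^\mu]+[\phi, G^\mu]\partial_t=\phi'G^\mu+[\phi, \partial_tG^\mu].
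$$
By (\ref{mcc}), the resulting kernels have norm on $L^2(B_R)$ at most a constant times $\mu^{-1}\Gamma(t-t')$, or $\Gamma(t-t')$ if one derivative falls on $G^\mu$. Here
$$
\Gamma(s)=\min(1, \la s \ra/T)\la s \ra^{-2}.
$$
These kernels vanish unless $\max(t, t') \geq T/2$.

For the part of $F'$ with $t' \geq T/4$, use $\|\Gamma\|_{L^1} \les T^{-1}\log T \les T^{-1/2}$. For the part with $t' \leq T/4$ we have $t-t' \geq T/4$, and the integral of $\Gamma$ over that range is $O(T^{-1})$. Young's inequality gives
$$
\|q_\mu\|_{L^2(\R \times B_R)} \les \mu^{-1}\mc E,\qquad \|\partial_t^jq_\mu\|_{L^2(\R \times B_R)} \les \lambda^{j-1}\min(1, \lambda/\mu)\,\mc E \quad (j \geq 1).
$$
The coefficients of $[P, \phi]$ are $O(1/T)$. Summing in $\mu$ and using (\ref{ell2}) with the first equation in (\ref{q}), we get
$$
\|q\|_{H^{k+1}(\R \times B_R)} \les \lambda^{k+\epsilon}\mc E.
$$
The right side of the second equation in (\ref{q}) has fixed compact spatial support, and its $H^k$ norm is $O(\lambda^{k+\epsilon}\mc E)$ for every $k$. Applying (\ref{led}) bounds $\phi w-(1-\chi_1)q$, and hence $\phi w$. This proves the claim.

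Starting from $e_0$ and using (\ref{improve}) twice, we obtain the bound
\be\lb{local}
e(T)=\lambda^{3/2+3\kappa+2\epsilon}\la T \ra^{-1}.
\ee

\smallskip
\emph{Step 3: pointwise decay.}
By (A), the energy estimate on $[t-1, t]$ is uniform in $t$. Together with (\ref{F}) and (\ref{local}) it gives $\|w(t)\|_{H^{k+1}(\Sigma_R)} \les \lambda^ke(t)$. By (\ref{agmon}), $|w(t)| \les \lambda^{1/2}e(t)$ on $\Sigma_R$.

Take $R=4^4R_*$ and let $|x|>R$. For $y$ in the spatial support of $F'$ and $|s| \leq 1$ we have $E(s, x, y)=0$. Hence
$$
w(t, x)=\iint (1+s)E(s, x, y) \cdot \frac {\zeta(s)}{1+s}F'(t-s, y) \,dy\,ds.
$$
By (\ref{mb}), the first factor is bounded in $H^{-1/2-\epsilon}_sL^2(B_R)$, uniformly in $x$. Considering separately $s \geq t/2$ and $s \leq t/2$, the second factor has norm
$$
\les \lambda^k\big(\la t \ra^{-1}e_0+e(t/2)\big) \les \lambda^ke(t)
$$
in $H^k_sL^2$, for $k=0, 1$. By interpolation $|w(t, x)| \les \lambda^{1/2+\epsilon}e(t)$. This proves (\ref{goal}).
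\end{proof}

\subsection{Kerr black holes}
\begin{proof}[Proof of Theorem \ref{thm2}]
The hypersurface $r=M$ lies between the two horizons, so it is spacelike and future-directed causal curves leave $\mc M$ through it. Thus (A) holds. For large $r$ the metric differs from the spherically symmetric Schwarzschild metric by a symbol of order $-2$, so (B) holds with $\delta=1$.

For (C) we quote the known resolvent estimate. Let $\mc R(\omega)$ be the outgoing resolvent of $\Box_g$, and let $H^s_\omega$ be the Sobolev space of extendible distributions with norm defined by $(1+\omega^2-\Delta)^{s/2}$. If $|\mathfrak a|<M$, the forward solution of $\Box_gw=F$ is given by $\hat w(\omega)=\mc R(\omega)\hat F(\omega)$. Moreover, for $s>\frac12$, $\kappa>0$, and $f$ supported in $\Sigma_R$,
\be\lb{res}
\|\mc R(\omega)f\|_{H^s_\omega(\Sigma_R)} \les \la \omega \ra^\kappa\|f\|_{H^{s-1}_\omega},\quad \omega \in \R.
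\ee
For bounded $\omega$ this is the Fredholm theory of \cite{Vas1} and \cite{Vas2} together with mode stability \cite{Whi}, \cite{Shl}. For large $\omega$ it is the semiclassical estimate of \cite{Vas1}, with the logarithmic loss at the normally hyperbolic trapped set given by \cite{WunZwo}, \cite{Dya1}, and \cite{Dya2}. See \cite[Sections 2 and 4]{Hin} for the combination of these results in the full subextremal range.

Taking $s=k+1$ in (\ref{res}) and using Plancherel's identity gives (\ref{led}) for every $\kappa>0$. Note that (\ref{led}) does not depend on the choice of stationary time function. Theorem \ref{thm1} now applies.
\end{proof}

The small loss in (\ref{res}) matters only for the value of $\sigma$. Any polynomial loss would give the same $t^{-1}$ decay for smoother data.

\subsection{Nontrapping metrics and a perfect lens}
\begin{proof}[Proof of Theorem \ref{thm3}]
The operator $P=-\sqrt{|g|}\,\Box_g$ is stationary, symmetric, nontrapping, and asymptotically flat. By \cite[Theorem 2.12]{MeStTa}, such an operator satisfies local energy decay without loss if and only if it has no exponentially growing modes and no eigenvalue or resonance at zero. Since $\partial_t$ is timelike, the conserved energy is comparable to $\|\partial u\|_2^2$, which excludes both. This gives (\ref{led}) with $k=\kappa=0$. Commuting with $\partial_t$ and using elliptic regularity gives all $k$. Theorem \ref{thm1} then proves the first assertion.

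For the second, let $L$ be large, $y_0=-Le_3$, and $x_0=Le_3$. Let $\psi$ be smooth, with $\psi=0$ on $(-\infty, -1]$ and $\psi=1$ on $[1, \infty)$. On $B_4$, with $x=(x', x_3)$, define
$$
\Phi(x)=(1-\psi(x_3))|x-y_0|+\psi(x_3)(2L-|x-x_0|),\qquad n=1+\chi(|x'|)(|\nabla\Phi|-1).
$$
Then $\Phi=L+x_3+O(1/L)$ in $C^\infty$. So $n-1$ is $O(1/L)$ in $C^\infty$, and it is supported in $\{|x'| \leq 2,\ |x_3| \leq 1\}$. Extend $n$ by $1$ and let $g=-dt^2+n^2dx^2$. For large $L$ this metric is nontrapping.

For $|x'|<1$ the gradient of $\Phi$ with respect to $n^2dx^2$ has length one, so its integral curves are unit-speed geodesics. For $x_3 \leq -1$ they are rays from $y_0$, and for $x_3 \geq 1$ they are rays toward $x_0$. Therefore all geodesics leaving $y_0$ in an open cone of directions around $e_3$ reach $x_0$ at time $2L$.

Given $\sigma<3$, choose $s$ with $\max(\sigma, 0)<s<3$. Let $u_0$ be a compactly supported classical conormal distribution at $y_0$, whose symbol has order $-s$, has nonzero principal part, and is supported in a narrow cone around $e_3$. Its part at frequency $\lambda$ has $L^1$ norm $O(\lambda^{-s})$, so $u_0 \in W^{\sigma, 1}$. Take $u_1=0$.

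The solution is the average of two half-waves. One travels away from the lens and is smooth near $x_0$ at time $2L$. The other is the image of $u_0$ under an elliptic Fourier integral operator of order zero, whose canonical transformation sends this cone in $T^*_{y_0}\R^3$ into $T^*_{x_0}\R^3$. By the composition theorem \cite[Section 25.2]{Hor}, near $x_0$ the function $u(2L)$ is a classical conormal distribution at $x_0$, with a nonzero principal symbol of order $-s$.

Consequently $\eta^{3-s}u(2L, x_0+\eta\,\cdot)$ converges to a nonzero distribution as $\eta \to 0$. The limit would be zero if $u(2L)$ were bounded, so (\ref{main}) fails.
\end{proof}

\end{document}
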